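\documentclass[11pt]{article}
\usepackage{amsmath, amssymb, amsthm}

\title{The birational motive of a generic algebra\\ of prime exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\def\Z{\mathbf{Z}}
\def\P{\mathbf{P}}
\def\LL{\mathbf{L}}
\def\arrow{\rightarrow}
\def\Gr{\mathrm{Gr}}
\def\St{\mathrm{St}}
\def\Hom{\mathrm{Hom}}
\def\Spec{\mathrm{Spec}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\maketitle

A smooth projective variety $X$ has {\it trivial birational motive} if the degree map $CH_0(X_F)\arrow\Z$ is bijective for every extension $F$ of the base field. Stably rational and retract rational varieties have this property. It is equivalent to the triviality of unramified cohomology with coefficients in every cycle module \cite{Merkurjev}. The property makes sense for the classifying space $BG$ of an affine algebraic group: take $X$ birational to $V/G$, for a generically free representation $V$. Totaro showed that it follows from the {\it weak Chow K\"unneth property}, which says that the Chow ring of $BG$ does not grow under field extensions \cite[Corollary 2.2]{Totaro}. He used this to turn known counterexamples to Noether's problem into counterexamples about Chow rings.

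In this paper, K\"unneth properties are used to prove a positive result. We consider the groups $GL(n)/\mu_d$, whose torsors are the central simple algebras of degree $n$ and exponent dividing $d$. The function field of $V/G$ is the center of a generic such algebra, and its rationality is an old problem. For $d=n$, this field is stably rational when $n$ divides $420$ (see \cite{BLB} and the recent summary in \cite[section 4.2]{BPT}) and retract rational when $n$ is squarefree \cite{Saltmanretract}. Exponent $2$ has been treated in degrees up to $8$ \cite{Beneish}. Beyond these cases, the published results concern unramified cohomology in degrees $2$ and $3$ \cite{SaltmanBr, SaltmanH3, MerkurjevH3}.

For an odd prime exponent $p$, the first unknown case is degree $p^2$. Here the generic algebra is not a tensor product of two algebras of degree $p$ \cite{Tignol, KarpenkoCH2}, so symbols do not give a parametrization. We show that {\it the center of the generic algebra of degree $p^2$ and exponent $p$ has trivial birational motive, for every prime $p$}. In particular, its unramified cohomology vanishes in all positive degrees. The same follows for the simple groups $SL(n)/\mu_m$ when $m$ is squarefree and no prime factor of $m$ has its cube dividing $n$ (Theorem \ref{main}). One example is the moduli space of cubic sevenfolds (Corollary \ref{hyper}).

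The proof constructs no parametrization. By the Merkurjev--Suslin theorem, a matrix algebra over the generic algebra occurs in a family of products of symbols over a torus. To return from this family to algebras of the original degree, one would need a zero-cycle of degree prime to $p$ on a twisted Grassmannian, and there is none. We find a substitute in algebraic cobordism, built from the Adams operation $\Psi^p$ of the tautological bundle (Theorem \ref{point}). The error terms come from subgroups which do have the weak Chow K\"unneth property. It follows that any nonconstant cobordism class on a constant variety, over the center of the generic algebra, is killed by powers of $p$, $v_1$ and $v_2$. By a theorem of Sechin \cite{Sechin}, such classes do not exist on varieties of dimension at most $p^2+p$. That is exactly the essential $p$-dimension of our algebras, by Baek and Merkurjev \cite{BM}.

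The idea of using a cobordism class in place of a zero-cycle of degree prime to $p$ comes from Rost's degree formula \cite{Rost}. Sechin's theorem rests on Vishik's symmetric operations \cite{Vishik}. The stratification arguments follow Molina Rojas and Vistoli \cite{MV, Vistoli} and Karpenko \cite{Karpenkocell}.

This falls well short of the general rationality problem for these groups. The method stops before degree $p^3$ for $p$ odd (Remark \ref{limit}). Also, we do not prove retract rationality, which is in general stronger than triviality of the birational motive, even for unirational varieties \cite{FL}.

\tableofcontents

\section{Notation}

The base field $k$ is algebraically closed of characteristic zero, and all other fields are extensions of $k$. Smooth varieties are quasi-projective. We fix a prime $p$ and write $R=\Z_{(p)}$. Chow groups of quotient stacks are those of Edidin and Graham \cite{EG}.

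The group $GL(n)/\mu_d$ is a central extension of $PGL(n)$ by $G_m$. By Hilbert's Theorem 90, its torsors over a field correspond bijectively, up to isomorphism, to central simple algebras of degree $n$ and exponent dividing $d$. For positive integers $a_1,\ldots,a_t$, put
$$G(a_1,\ldots,a_t)=(GL(a_1)\times\cdots\times GL(a_t))/\mu_p,$$
with $\mu_p$ embedded diagonally by scalars. In particular, $G(n)=GL(n)/\mu_p$.

If $G$ acts on a variety $Z$ and $P$ is a $G$-torsor over a field $F$, then $Z_P$ is the twisted form of $Z$ over $F$. Let $P$ be a $G(n)$-torsor with algebra $D$. Then $\Gr(a,n)_P$ is a generalized Severi--Brauer variety. It has a point over an extension field $E$ exactly when the index of $D_E$ divides $a$.

\section{Birational motives and essential dimension}
\label{birat}

This section states the main theorem and reduces it to a statement about varieties of small dimension.

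Let $G$ be an affine algebraic group over $k$. Choose a representation $V$ and a dense invariant open subset $U\subset V$ such that $U\arrow U/G$ is a $G$-torsor over a smooth variety. Let $L=k(U/G)$, let $P$ be the generic torsor over $L$, and let $X$ be a smooth projective compactification of $U/G$. The stable birational class of $X$ depends only on $G$, and the birational motive of $BG$ means that of $X$.

\begin{theorem}
\label{main}
Let $n$ and $d$ be positive integers and $m=\gcd(n,d)$. Suppose that $m$ is squarefree, and that $p^3\nmid n$ for every prime $p$ dividing $m$. Then the classifying spaces of $GL(n)/\mu_d$ and $SL(n)/\mu_m$ over $k$ have trivial birational motive. In particular, this holds for $GL(p^2)/\mu_p$ and $SL(p^2)/\mu_p$, for every prime $p$.
\end{theorem}

\begin{corollary}
\label{hyper}
Let $n\geq 4$ and $d\geq 3$ satisfy the assumptions of Theorem \ref{main}. Then every smooth projective model of the moduli space of hypersurfaces of degree $d$ in $\P^{n-1}$ has trivial birational motive. For example, this applies to cubic hypersurfaces in $\P^8$.
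\end{corollary}

\begin{proof}
A general such hypersurface has no nontrivial linear automorphisms \cite{MM}. So $GL(n)/\mu_d$ acts generically freely on the space of forms of degree $d$, with quotient birational to the moduli space.
\end{proof}

Return to an arbitrary group $G$. A $G$-torsor $Q$ over a field $F$ has a class $[Q]\in CH_0(X_F)$, defined as follows. The $F$-points of $U/G$ with fiber isomorphic to $Q$ are the images of the $F$-points of $U_Q$. Since $U_Q$ is a dense open subset of the affine space $V_Q$, these points are dense in $(U/G)_F$, and any two of them lie on the image of a line. So they all have the same class in $CH_0(X_F)$.

The class $[P]\in CH_0(X_L)$ is that of the generic point. If it comes from $CH_0(X;R)$, then the diagonal of $X$ decomposes with $R$ coefficients, and so $CH_0(X_F;R)\cong R$ by the degree for every $F$ \cite[proof of Theorem 2.1]{Totaro}.

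\begin{lemma}
\label{ed}
Suppose that there is a finite extension $L'/L$ of degree prime to $p$ such that $P_{L'}$ is defined over a subfield $K$ of transcendence degree at most $\delta$ over $k$. Suppose also that $CH_0(Y;R)\arrow CH_0(Y_L;R)$ is surjective for every smooth projective $k$-variety $Y$ of dimension at most $\delta$. Then $CH_0(X_F;R)\cong R$ for every field $F$.
\end{lemma}

\begin{proof}
Let $Y$ be a smooth projective model of $K$. The torsor over $K$ is induced by a rational map $g\colon Y\dashrightarrow U/G\subset X$. The closure of the graph of $g$ gives homomorphisms $g_*\colon CH_0(Y_F)\arrow CH_0(X_F)$, compatible with field extensions and norms. The inclusion $K\subset L'$ is a point $y\in Y(L')$ at which $g$ is defined, and $g_*[y]=[P]_{L'}$. Therefore
$$g_*(N_{L'/L}[y])=[L':L]\,[P].$$
By assumption $N_{L'/L}[y]$ comes from $CH_0(Y;R)$. So $[P]$ comes from $CH_0(X;R)$.
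\end{proof}

\begin{proof}[Proof of Theorem \ref{main}, given Theorem \ref{constant}]
First let $G=G(q)$, with $q=p$ or $q=p^2$. Theorem \ref{constant} gives the second hypothesis of Lemma \ref{ed}, with $\delta=p$ if $q=p$ and $\delta=p^2+p$ if $q=p^2$. The first hypothesis holds with the same $\delta$. Indeed, an algebra of degree $p$ becomes a symbol algebra over an extension of degree prime to $p$, and $2\leq p$. An algebra of degree $4$ and exponent $2$ is a product of two quaternion algebras, by Albert's theorem, and $4\leq 6$. For $p$ odd, Baek and Merkurjev proved that the essential $p$-dimension of algebras of degree $p^2$ and exponent dividing $p$ is $p^2+p$ \cite{BM}. So $BG(q)$ has trivial birational motive with $R$ coefficients.

Now let $G=GL(n)/\mu_d$. It suffices to show, for each prime $p$, that $[P]$ equals the class of the trivial torsor in $CH_0(X_L;\Z_{(p)})$. By taking norms, this can be checked over a finite extension $L'/L$ of degree prime to $p$. Choose $L'$ to split the prime-to-$p$ part of the generic algebra $A$. If $p\nmid m$, then $A_{L'}$ is split and we are done. Otherwise $A_{L'}\cong M_{n/q}(A')$, where $A'$ has degree $q\in\{p,p^2\}$ and exponent dividing $p$.

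Let $X'$ be a model of $BG(q)$, with generic algebra $D$. The algebra $M_{n/q}(D)$ determines a rational map $g\colon X'\dashrightarrow X$. On a dense open subset, $g$ takes a point with algebra $B$ to a point with algebra $M_{n/q}(B)$. By the density noted above, $g_*[B]=[M_{n/q}(B)]$ for every $B$ over every field. We have shown that $[A']=[M_q(L')]$ in $CH_0(X'_{L'};R)$. Applying $g_*$ gives the result for $GL(n)/\mu_d$.

Finally, $SL(n)/\mu_m$ is a normal subgroup of $GL(n)/\mu_m$ with quotient $G_m$. The corresponding quotients of $U$ differ by a $G_m$-torsor, so they are stably birational.
\end{proof}

\section{The weak Chow K\"unneth property in small index}

Say that a quotient stack $\mathcal{Z}$ over $k$ is {\it weak CK} if $CH_*(\mathcal{Z};R)\arrow CH_*(\mathcal{Z}_F;R)$ is surjective for every field $F$. Here we prove this property for the groups which appear in the error terms of the main argument.

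We use three standard facts. First, a stack with a finite stratification by weak CK stacks is weak CK, by the localization sequence. Second, if $V\neq 0$ is a representation of $G$ and $(V-0)/G$ is weak CK, then so is $BG$. This follows by induction on $i$ from the exact sequence
$$CH^{i-\dim V}BG\arrow CH^iBG\arrow CH^i((V-0)/G)\arrow 0.$$
Third, a group and a Levi subgroup of it have the same Chow ring, by homotopy invariance. Note also that $B(\Z/p)$ and the classifying stacks of tori are weak CK, and that the property is preserved by taking the product with $G_m$ or $BG_m$.

\begin{lemma}
\label{euclid}
Suppose that $BG(b)$ is weak CK for every divisor $b$ of $\gcd(a_1,\ldots,a_t)$. Then $BG(a_1,\ldots,a_t)$ is weak CK.
\end{lemma}

\begin{proof}
Use induction on $\sum a_i$. The case $t=1$ is part of the hypothesis. For $t\geq 2$, the group acts linearly on $\Hom(k^{a_1},k^{a_2})$. The nonzero orbits are indexed by the rank $\rho\geq 1$. The stabilizer of a map of rank $\rho$ has Levi subgroup
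$$G(\rho,a_1-\rho,a_2-\rho,a_3,\ldots,a_t),$$
where zero entries are omitted. The sum of the entries has dropped by $\rho$, and their greatest common divisor divides the original one. So every nonzero orbit gives a weak CK stack.
\end{proof}

Since $G(1)\cong G_m$, the lemma applies whenever the $a_i$ have no common factor.

The next lemma can also be extracted from Vistoli's computation for $PGL(p)$ \cite{Vistoli}. We include a short proof.

\begin{lemma}
\label{degreep}
The stack $BG(p)$ is weak CK.
\end{lemma}

\begin{proof}
The projection and the determinant identify $G(p)$ with $PGL(p)\times G_m$. Let $T$ be the diagonal torus of $PGL(p)$, and let $K=T\rtimes \Z/p$ be generated by $T$ and the cyclic permutation matrix.

We first show that $BK$ is weak CK. The group $K$ acts by conjugation on the span of the matrix units $E_{i,i+1}$, $i\in\Z/p$. On the open subset where all $p$ coordinates are nonzero, the product of the coordinates is a $T$-torsor over $G_m$, and $\Z/p$ acts trivially on the base. This stratum gives the stack $G_m\times B(\Z/p)$. The nonempty proper subsets of the coordinates are permuted freely by $\Z/p$. The vectors with such a subset as support form one $T$-orbit, whose stabilizer is a subtorus. So all the nonzero strata are weak CK, and hence so is $BK$.

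Let $Z\subset \P(M_p)$ be the scheme of lines spanned by matrices with characteristic polynomial of the form $x^p-c$. It is cut out by equations of degrees $1,2,\ldots,p-1$. The lines with $c\neq 0$ form one $G(p)$-orbit, with stabilizer $K\times G_m$. The others form finitely many orbits of nilpotent lines. All these orbits have dimension at most $p^2-p$. So $Z$ is a complete intersection of degree $(p-1)!$.

Consider a nonzero nilpotent matrix whose Jordan block sizes have multiplicities $m_1,\ldots,m_t$. These integers have no common factor, since $p$ is prime. The stabilizer of the line it spans has Levi subgroup $G_m\times G(m_1,\ldots,m_t)$, where the first factor scales the matrix. By Lemma \ref{euclid}, the stack $Z/G(p)$ is therefore weak CK.

Let $\pi\colon Z/G(p)\arrow BG(p)$ be the projection and $\xi=c_1(O(1))$. Over any field, $\pi_*(\xi^{\dim Z}\cap\pi^*\gamma)=(p-1)!\,\gamma$. So $\pi_*$ is surjective with $R$ coefficients, and the lemma follows.
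\end{proof}

\section{Algebraic cobordism}

We collect the facts that we need about the algebraic cobordism of Levine and Morel \cite{LM}. Write $\Omega^*(Z)$ for the cobordism ring of a smooth variety $Z$ over a field $F$, {\it tensored with $R$}. Then $\Omega^*(\Spec\, F)=\LL$ is the Lazard ring tensored with $R$, whatever the field $F$. There are pullbacks, projective pushforwards, and Chern classes of elements of $K_0$. These satisfy the projection formula and transverse base change, and they commute with field extensions. For $Z$ projective, we write $\int\colon\Omega^*(Z)\arrow\LL$ for the pushforward to a point.

Restriction to an open subset is surjective, and the cobordism of a generic fiber is the direct limit over open subsets of the base. Pullback along a torsor for a vector bundle is bijective. It follows that
\begin{equation}
\label{open}
\Omega^*(Z)\cong\Omega^*(O\times Z)\cong\Omega^*(Z_{F(O)})
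\end{equation}
for every dense open subset $O$ of an affine space over $F$. (For injectivity, restrict to an $F$-point of $O$.)

We have $\Omega^*(Z)\otimes_{\LL}R=CH^*(Z;R)$. When graded by dimension, $\Omega^*(Z)$ vanishes in negative degrees. So the graded Nakayama lemma applies: {\it homogeneous classes whose images generate $CH^*(Z;R)$ generate $\Omega^*(Z)$ over $\LL$.}

Let $[p](x)$ be the $p$-series of the universal formal group law, and let $v_h\in\LL$ be its coefficient of $x^{p^h}$. Thus $v_0=p$. Put $I_h=(v_0,\ldots,v_{h-1})$, with $I_0=0$. The ideal $I_h$ is prime and does not contain $v_h$, and
\begin{equation}
\label{pseries}
[p](x)\equiv x^{p^h}(v_h+\text{terms divisible by }x)\pmod{I_h}
\end{equation}
\cite[Appendix A2]{Ravenel}.

We use Sechin's structure theorem \cite{Sechin}, localized at $p$.

\begin{theorem}[Sechin]
\label{sechin}
Let $Z$ be a smooth variety over a field of characteristic zero. Each graded piece of the filtration of $\Omega^*(Z)$ by codimension of support is a union of finitely presented $\LL$-submodules with the following property. Each has a finite filtration whose quotients are either free or cyclic of the form $(\LL/I_h)\,x$, with $h\geq 1$ and
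$$\deg x\geq \frac{p^h-1}{p-1}.$$
\end{theorem}

\begin{corollary}
\label{injective}
If $\dim Z\leq p+p^2+\cdots+p^s$, then multiplication by $v_s$ is injective on $\Omega^*(Z)$.
\end{corollary}

\begin{proof}
Since $\Omega^i(Z)=0$ for $i>\dim Z$, only modules $\LL/I_h$ with $h\leq s$ occur in Theorem \ref{sechin}. These are domains in which $v_s$ is not zero. The filtration by codimension is finite, and so the result follows.
\end{proof}

\section{A substitute for a point on a twisted Grassmannian}

Let $n=p^s$ with $s\geq 1$, let $G=G(n)$, and let $N=nr$ be a multiple of $n$. Let $\St$ be the variety of injective linear maps $k^n\arrow k^N$. Then
$$\St/\mu_p\arrow\Gr(n,N)$$
is a $G(N)$-equivariant $G$-torsor. So every twist of $\Gr(n,N)$ by a $G(N)$-torsor carries a tautological $G$-torsor.

Let $\psi$ be the virtual representation of $GL(n)$ with character $t_1^{-p}+\cdots+t_n^{-p}$. Its irreducible constituents are homogeneous of degree $-p$, so it is a virtual representation of $G$. Any $G$-torsor over a smooth variety therefore has a characteristic class
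$$\theta=c_n(\psi)\in\Omega^n.$$
This is the step that uses exponent $p$. The class $\theta$ exists on every twisted Grassmannian as above, whether or not it has a rational point. We now compare its powers with the class of a point when there is one.

Write $k^N=k^n\otimes k^r$, and map $G$ to $G(N)$ by $g\mapsto g\otimes 1$. Let $e_1,\ldots,e_r$ be the standard basis of $k^r$. For a $G$-torsor $P$ over a field $F$, put
$$W=\Gr(n,N)_P,\qquad Z=\Gr(n/p,n)_P.$$
The subspace $k^n\otimes e_1$ is fixed by $G$, and so it gives an $F$-point $w$ of $W$. The fiber of the tautological torsor at $w$ is $P$. Let $\Lambda\subset\Omega^*(W)$ be the image of the pushforward from $W\times_F Z$. It is an ideal, by the projection formula.

\begin{theorem}
\label{point}
Let $0\leq h\leq s$ and $e=(N-n)/p^h$. Then
$$\theta^e\equiv v_h^{ne}[w]\pmod{I_h\Omega^*(W)+\Lambda}.$$
\end{theorem}

\begin{proof}
Put $\delta=\theta^e-v_h^{ne}[w]$. We first compute over an algebraic closure $\overline{F}$. Let $S$ be the tautological subbundle, and let $x_1,\ldots,x_n$ be the Chern roots of $S^*$. Then $\theta=\prod_i [p](x_i)$. By (\ref{pseries}),
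$$\theta^e\equiv c_n(S^*)^{N-n}(v_h^{ne}+u)\pmod{I_h},$$
where $u$ lies in the ideal generated by the Chern classes of $S^*$ of positive degree. The point $w$ is the transverse zero locus of a section of $(S^*)^{\oplus (N-n)}$. So $c_n(S^*)^{N-n}=[w]$, and $u[w]=0$. Thus
\begin{equation}
\label{geometric}
\delta_{\overline{F}}\in I_h\Omega^*(W_{\overline{F}}).
\end{equation}

Next we find generators of $\Omega^*(W)$. For $1\leq i\leq r$, let $W_i\subset W$ be the twist of the Grassmannian of $n$-planes in $k^n\otimes\langle e_1,\ldots,e_i\rangle$. The flag formed by these $r$ subspaces filters each $n$-plane, and the graded pieces are subspaces of $k^n$ of some dimensions $a_1,\ldots,a_r$ with sum $n$. Fixing these dimensions gives a $G$-invariant stratification of $\Gr(n,N)$, and hence a stratification of $W$.

If $a_i=n$ for some $i$, the stratum is the representation $\Hom(k^n,k^n)^{i-1}$ of $G$. Its twist is an affine space with closure $W_i$. Every other stratum maps to $\Gr(a,n)_P$ for some $0<a<n$. Over the residue field of any point of such a stratum, the algebra of $P$ has index dividing $\gcd(a,n)$, and hence dividing $n/p$. So a subvariety $C\subset W$ whose generic point lies in such a stratum has a rational map to $Z$. A resolution of $C$ on which this map is a morphism gives a class in $\Lambda$ lifting $[C]$.

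By the localization sequence, these subvarieties $C$ together with the $W_i$ generate the Chow groups of $W$. By Nakayama's lemma, we can write
$$\delta=\sum_{i=1}^r\lambda_i[W_i]+\epsilon,\qquad \lambda_i\in\LL,\quad \epsilon\in\Lambda.$$

Let $J\subset\LL$ be the image of $\int\colon\Omega^*(Z)\arrow\LL$. Then $\int\Lambda\subset J$ and $J\Omega^*(W)\subset\Lambda$. It remains to show that each $\lambda_i$ lies in $I_h+J$.

Let $W'_j\subset W$ be the twist of the Grassmannian of $n$-planes in $k^n\otimes\langle e_j,\ldots,e_r\rangle$. Then $W_i$ and $W'_j$ are disjoint for $i<j$, and they meet transversely in one rational point for $i=j$. So the matrix $\int[W_i][W'_j]$ is triangular with diagonal entries $1$. The element $\int\delta[W'_j]$ of $\LL$ can be computed over $\overline{F}$, and so it lies in $I_h$ by (\ref{geometric}). Also, $\int\epsilon[W'_j]$ lies in $J$. Inverting the matrix gives $\lambda_i\in I_h+J$.
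\end{proof}

\section{Chow groups over the center of the generic algebra}

We now prove the result used in section \ref{birat}. Let $n=p^s$ and $G=G(n)$, and let $V$, $U$, $L$ and $P$ be as in that section.

\begin{theorem}
\label{constant}
Suppose that $s=1$ or $s=2$. More generally, let $s\geq 1$ and suppose that $BG(p^j)$ is weak CK for all $j<s$. Let $Y$ be a smooth projective variety over $k$ with
$$\dim Y\leq p+p^2+\cdots+p^s.$$
Then $CH_*(Y;R)\arrow CH_*(Y_L;R)$ is surjective.
\end{theorem}

By Lemma \ref{degreep}, the general hypothesis does hold for $s\leq 2$. We assume it for the rest of this section. Call a class in $\Omega^*(Y_L)$ {\it constant} if it comes from $\Omega^*(Y)$, and let $\mathcal{N}$ be the quotient of $\Omega^*(Y_L)$ by the constant classes. The next two lemmas hold for smooth projective $Y$ of any dimension.

\begin{lemma}
\label{error}
Let $Z=\Gr(n/p,n)_P$. The image of the pushforward $\Omega^*(Z\times_L Y_L)\arrow\Omega^*(Y_L)$ consists of constant classes.
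\end{lemma}

\begin{proof}
The variety $Z$ is the generic fiber of $\mathcal{Z}=(U\times\Gr(n/p,n))/G$ over $U/G$. Over any field, the Chow ring of $\mathcal{Z}$ is a quotient of the $G$-equivariant Chow ring of $\Gr(n/p,n)$, which is the Chow ring of $BG(n/p,n-n/p)$. So $\mathcal{Z}$ is weak CK, by Lemma \ref{euclid}.

It follows that $CH_*(\mathcal{Z};R)\otimes CH_*(Y;R)\arrow CH_*(\mathcal{Z}\times Y;R)$ is surjective, by the localization sequence and induction on closed subsets of $Y$, as in \cite[proof of Theorem 4.1]{Totaro}. By Nakayama's lemma, $\Omega^*(\mathcal{Z}\times Y)$ is generated by external products. Restricting to the generic fiber, $\Omega^*(Z\times_L Y_L)$ is generated by classes $z\times y$ with $z\in\Omega^*(Z)$ and $y\in\Omega^*(Y)$. Such a class pushes forward to $(\int z)\,y$, which is constant.
\end{proof}

\begin{lemma}
\label{nilpotent}
Each of $v_0,v_1,\ldots,v_s$ acts nilpotently on $\mathcal{N}$.
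\end{lemma}

\begin{proof}
We begin by putting the twisted Grassmannian of $P$ into a family over a torus. By the Merkurjev--Suslin theorem \cite{MS}, the algebra $D$ of $P$ is Brauer equivalent to a tensor product of $m$ symbol algebras of degree $p$ over $L$. Adding trivial symbols, we can take $m\geq s$. Put $N=p^m$ and $r=N/n$.

The diagonal matrix whose entries are the $p$th roots of unity, taken in cyclic order, commutes modulo $\mu_p$ with the cyclic permutation matrix. Tensor products of these matrices define a homomorphism $(\mu_p)^{2m}\arrow G(N)$. Let $T=(G_m)^{2m}$ over $k$. The $p$th power map of $T$ is a $(\mu_p)^{2m}$-torsor, and it induces a $G(N)$-torsor over $T$. Its fibers over field-valued points are the tensor products of $m$ symbol algebras. So there is a point $x\in T(L)$ whose algebra is $M_r(D)$. Since a $G(N)$-torsor is determined by its algebra, the torsor at $x$ is induced from $P$ by $g\mapsto g\otimes 1$.

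Let $\pi\colon\mathcal{W}\arrow T$ be the associated bundle with fiber $\Gr(n,N)$. This morphism is smooth and projective. The variety $\mathcal{W}$ carries a tautological $G$-torsor, and hence a class $\theta$. The fiber over $x$, with its torsor, is the variety $W$ of Theorem \ref{point} over $F=L$. It contains the $L$-point $w$.

Let $\gamma\in\Omega^*(Y_L)$. We claim that there is a class $\Gamma\in\Omega^*(\mathcal{W}\times Y)$, {\it defined over $k$}, whose restriction to $w\times Y$ is $\gamma$.

By Jouanolou's trick \cite{Jouanolou}, there is an affine variety $\mathcal{W}'$ which is a torsor for a vector bundle over $\mathcal{W}$. Choose a second pair $U'\subset V'$ like $U\subset V$, with $V'-U'$ of codimension greater than $\dim\mathcal{W}'$. Put $B=(V\times U')/G$. Extend $\gamma$ to a class on $U/G\times Y$, pull it back to $(U\times U')/G\times Y$, and extend the result to a class $\Gamma_B$ on $B\times Y$.

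Let $b\in B(L)$ be any point whose $G$-torsor is isomorphic to $P$. Then $\Gamma_B$ restricts to $\gamma$ at $b$. Indeed, every such point lifts to an $L$-point of $(V\times U')_P$, which is open in an affine space. By (\ref{open}), the restriction is therefore independent of $b$. It equals $\gamma$ when $b$ is an $L$-point of $(U\times U')/G$ lying over the generic point of $U/G$. Such a point exists, because that fiber is $U'_P$.

The tautological torsor and the representation $V\oplus V'$ give a vector bundle on $\mathcal{W}'$. It is globally generated, since $\mathcal{W}'$ is affine. By the assumption on codimension, a general section lands in the open subset corresponding to $V\times U'$. Such a section defines a morphism $f\colon\mathcal{W}'\arrow B$ inducing the tautological torsor. By homotopy invariance, the pullback of $\Gamma_B$ by $f$ comes from a class $\Gamma$ on $\mathcal{W}\times Y$. The point $w$ lifts to an $L$-point of $\mathcal{W}'$, and its image in $B$ has torsor $P$. This proves the claim.

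Now let $0\leq h\leq s$ and $e=(N-n)/p^h$, and consider
$$\beta=(\pi\times 1_Y)_*(\theta^e\cdot\Gamma)\in\Omega^*(T\times Y).$$
By (\ref{open}), $\beta$ comes from $\Omega^*(Y)$. So its restriction $\beta(x)\in\Omega^*(Y_L)$ is constant. By base change, $\beta(x)$ is the pushforward of $\theta^e\cdot\Gamma$ from $W\times_L Y_L$. By Theorem \ref{point}, we can write
$$\theta^e=v_h^{ne}[w]+\iota+\epsilon$$
on $W$, with $\iota\in I_h\Omega^*(W)$ and $\epsilon\in\Lambda$. The first term contributes $v_h^{ne}\gamma$ to $\beta(x)$. The second contributes an element of $I_h\Omega^*(Y_L)$. By the projection formula, the third contributes a class pushed forward from $W\times_L Z\times_L Y_L$, and hence from $Z\times_L Y_L$. That class is constant, by Lemma \ref{error}.

The integer $e$ does not depend on $\gamma$. So we have shown that
$$v_h^{ne}\,\mathcal{N}\subset (v_0,\ldots,v_{h-1})\,\mathcal{N}$$
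for each $0\leq h\leq s$. The lemma follows by induction on $h$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{constant}]
The field $L$ is contained in $k(U)$, and $\Omega^*(Y)\cong\Omega^*(Y_{k(U)})$ by (\ref{open}). So the constant classes form a direct summand of the $\LL$-module $\Omega^*(Y_L)$, and $\mathcal{N}$ is isomorphic to a submodule of $\Omega^*(Y_L)$. By Corollary \ref{injective}, applied over the field $L$, the element $v_s$ acts injectively on $\mathcal{N}$. By Lemma \ref{nilpotent}, it acts nilpotently. Therefore $\mathcal{N}=0$. Since $\Omega^*(Y_L)$ maps onto $CH^*(Y_L;R)$, the theorem follows.
\end{proof}

This completes the proof of Theorem \ref{main}.

\begin{remark}
\label{limit}
There are two obstacles to treating degree $p^s$ for $p$ odd and $s\geq 3$. First, we do not know whether $BG(p^2)$ is weak CK. Second, the upper bound for the essential $p$-dimension in \cite{BM} is $p^{2s-2}+p^{s-1}$, which then exceeds the range $p+\cdots+p^s$ of Theorem \ref{constant}. The two numbers agree when $s=2$.
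\end{remark}

\end{document}
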